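# Two Matroids Are Harder Than One for Monotone Submodular Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** A monotone submodular function can be maximized within a factor $1-1/e$ over one matroid, and a linear function can be maximized exactly over two. Whether the factor $1-1/e$ extends to two matroids has remained open.

We show that it does not. There is an absolute constant $\delta>0$ such that a $(1-1/e-\delta)$-approximation requires $\exp(\Omega(|E|^{1/4}))$ value queries on a ground set $E$. The bound is unconditional and applies to randomized algorithms. It holds for two partition matroids, even when every element has a vanishing share of the optimal value. The proof exhibits a fractional perfect matching that cannot be rounded without positive correlations, and then builds a submodular function that charges for them. The constant $\delta$ is very small, and we do not determine the optimal ratio.

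## 1 Introduction

Many subset selection problems ask to maximize a monotone submodular function under a structured constraint. Torrico et al. (2017) reduced the robust version, with $k$ objectives, to the version with one. Any $(1-\beta)$-approximation algorithm yields a union of $\lceil\log_{1/\beta}(2k/\epsilon)\rceil$ feasible sets that reaches a $1-\epsilon$ fraction of the robust optimum. For one matroid the best value of $\beta$ is $1/e$, and their bound is tight. For several matroids they use the greedy algorithm, and the best value of $\beta$ is unknown already for two.

Two matroids, which include bipartite matchings, are the critical case. For three, linear objectives are already hard to approximate. For two, there were good reasons to hope for $1-1/e$:

1. Linear optimization is exact, so continuous greedy finds a fractional solution worth a $1-1/e$ fraction of the optimum (Calinescu et al., 2011).
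2. Such a solution can be rounded so that linear functions with small coefficients are nearly preserved (Chekuri et al., 2011), and elements of large value can be enumerated.

We prove that the ratio $1-1/e$ is nevertheless unattainable.

### 1.1 Problem Formulation

For a set function $g$, write $\partial_e g(S)=g(S+e)-g(S)$ and $\partial_{ee'}g=\partial_e\partial_{e'}g$, where $e,e'\notin S$ are distinct. The function is *monotone* if $\partial_e g\ge0$, *submodular* if $\partial_{ee'}g\le0$, and *supermodular* if $\partial_{ee'}g\ge0$. We study
$$\max\{f(S):S\in\mathcal I_1\cap\mathcal I_2\},$$
where $(E,\mathcal I_1)$ and $(E,\mathcal I_2)$ are matroids and $f$ is monotone submodular. The algorithm knows the matroids and may query $f$ on any set. In our instances the feasible sets are the matchings of a bipartite multigraph.

We also need a rounding problem. Let $H$ be a bipartite multigraph with $n$ vertices per side, whose edges are split into $d$ perfect matchings called *colors*. A *tagged matching* is a matching $M$ of $H$ with a tag on each edge, taken from an arbitrary finite set. The *state* of an edge of $M$ is its pair (color, tag). Let $ns_\omega$ be the number of edges in state $\omega$. For a symmetric doubly stochastic matrix $P$ indexed by the edges of $H$, define
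$$\operatorname{conf}_P(M)=\frac1n\sum_{g,g'\in M}P(g,g')\,\mathbf 1[g\text{ and }g'\text{ have different states}].$$

### 1.2 Results and Contributions

**Theorem 1.** *There are constants $\delta,c_0>0$ and arbitrarily large bipartite multigraphs $(V,E)$, each with a distribution over monotone submodular functions $f$, for which the following holds. Any algorithm that makes at most $\exp(c_0|E|^{1/4})$ value queries and returns a matching obtains value at most*
$$(1-1/e-\delta)\cdot\mathrm{OPT}$$
*with probability $1-o(1)$. Moreover, the optimum is a perfect matching, and every single element has value $O(|E|^{-1/2})\cdot\mathrm{OPT}$.*

The theorem rests on the following obstruction to rounding the point $(1/d,\dots,1/d)$.

**Theorem 2.** *There are $d$ and $\epsilon>0$ such that, for all large $n$, some $H$ as above admits no random tagged matching with all of the following properties:*

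*(a) $\mathbb E|M|\ge(1-\epsilon)n$;*

*(b) $\mathbb E\sum_\omega s_\omega^2\le\epsilon$;*

*(c) $\mathbb E\operatorname{conf}_P(M)\le 1/d+\epsilon$ for every symmetric doubly stochastic $P$.*

Condition (b) says that states are rare. Condition (c) says that edges in different states appear together no more often than under independent sampling. With one matroid all three conditions are easy to meet: let each left vertex choose a color and a tag independently.

Section 2 derives Theorem 1 from Theorem 2. It perturbs the classical hard function for a cardinality constraint so that violating (a)–(c) is penalized, while a hidden optimum escapes the penalty.

Section 3 proves Theorem 2 for a random $H$. Conditions (a)–(c) force $M$ to be invariant under many reflections of the covering tree of $H$, up to a $1/d$ fraction of its edges. The reflected edges form a set with a very short description. Such a set overlaps itself as often as a random set does, and these overlaps cost more than $1/d$. Section 4 records consequences.

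### 1.3 Related Work

The ratio $1-1/e$ is optimal for a cardinality constraint (Nemhauser and Wolsey, 1978; Feige, 1998), and it is attained for any matroid (Calinescu et al., 2011; Filmus and Ward, 2014). For two matroids, greedy gives $1/3$ (Fisher et al., 1978) and local search gives $1/2-\epsilon$ (Lee et al., 2010). To our knowledge, no hardness beyond $1-1/e$ was known for this problem.

For many matroids there are recent algorithms by Feldman and Ward (2026) and Singer and Thiery (2026). Hardness results such as that of Lee et al. (2025) concern linear objectives, so they cannot apply to two matroids. Stronger lower bounds for matchings are known in the streaming model (Feldman et al., 2022), and when the output must be exactly a perfect matching (Chekuri et al., 2026).

Hiding an optimum among symmetric elements, and smoothing the function near typical queries, are ideas of Mirrokni et al. (2008) and Vondrák (2013). The symmetry-gap method relaxes a constraint to its polytope, over which continuous greedy attains $1-1/e$. We therefore keep the unit vertex capacities. Our counting argument is in the spirit of graph containers (Kleitman and Winston, 1982; Sapozhenko, 1987) and of entropy obstructions on random regular graphs (Backhausz and Szegedy, 2018).

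## 2 The Oracle Lower Bound

In this section we assume Theorem 2 and prove Theorem 1.

### 2.1 Background

We use four elementary facts.

**Fact 1.**

1. *A product of nonnegative, nonincreasing, supermodular functions has the same three properties.*
2. *A convex nonincreasing function of a monotone submodular function is nonincreasing and supermodular.*
3. *Let $N\ge1$. If $\partial_eU,\partial_{e'}U\ge\frac1{2N}$ and $\partial_{ee'}U\le\frac1{10N^2}$ at a set $S$, then $\partial_{ee'}\exp(-U)\ge0$ at $S$.*
4. *If $\chi'$ is Lipschitz, then $\partial_{ee'}\chi(g)=\chi'(x)\,\partial_{ee'}g+O(|\partial_eg|\,|\partial_{e'}g|)$ for an intermediate point $x$.*

The next lemma provides a substitute for the product $kk'$ that has bounded marginals. Its proof is in the Appendix.

**Lemma 1.** *For every $\gamma\in(0,1)$ there are $\kappa,\lambda:\mathbb Z_+^2\to\mathbb R_+$ with the following properties.*

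1. *$\kappa$ is symmetric, $\kappa(0,0)=0$ and $\kappa(1,1)\ge1$. The function $\lambda$ is bounded and nondecreasing.*
2. *$0\le\kappa(k+1,k')-\kappa(k,k')\le\lambda(k,k')\le k'+2\gamma(k+k'+1)$.*
3. *For each of the three second-difference operators $\partial$, we have $\partial\kappa(k+1,k')\ge0.9\,\partial\kappa(k,k')\ge0$ and $-0.1\,\partial\kappa\le\partial\lambda\le0$.*

### 2.2 The Instance and the Penalty

Take $d$, $\epsilon<1$ and $H$ from Theorem 2. Put
$$c=\epsilon/100,\qquad Z=\lceil6/c\rceil,\qquad \gamma=c/(20Z),\qquad N=n^2.$$
By the minimax theorem, some convex combination of (a)–(c) is violated by every matching with tags in $[Z]$. The quantities $1-|M|/n$ and $\sum s_\omega^2$ are nonnegative, so we may raise their coefficients to $1$. Hence there are $\alpha\in[0,1]$ and $P$ such that every such $M$ satisfies
$$1-\frac{|M|}n+\sum_\omega s_\omega^2+\alpha\Big(\operatorname{conf}_P(M)-\frac1d\Big)\ge\epsilon.\tag{1}$$

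**The graph.** Take $n$ disjoint copies of $H$. A *slot* is a triple (copy, edge of $H$, tag in $[Z]$), and it has a state as before. Replace each slot by $N$ parallel edges. These form the ground set $E$, so $|E|=dZn^4$.

For $S\subseteq E$, let $s=|S|/N$. Let $k_\sigma$ count its elements in slot $\sigma$, and let $ns_{b,\omega}$ count its elements with state $\omega$ in copy $b$.

**The hidden optimum.** Choose a uniform state $\omega_b$ for each copy $b$. Then choose a uniform element from each slot of that state in that copy. All choices are independent. The result is a perfect matching $O$ of size $N$. For $S\subseteq E$ write
$$A=S\setminus O,\qquad T=S\cap O,\qquad a=|A|/N,\qquad t=|T|/N.$$

**The penalty.** Suppose slots $\sigma,\sigma'$ lie in the same copy, on edges $g,g'$, and have different states. Then let $w(\sigma,\sigma')=2\alpha P(g,g')$. For all other pairs let $w=0$. The row sums of $w$ are at most $2\alpha Z$. Put
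$$q_J(x)=J^2\big(e^{-x/J}-1+x/J\big),\qquad q=q_{20},$$
and define
$$Q(S)=\frac1N\sum_{\{\sigma,\sigma'\}}w(\sigma,\sigma')\,\kappa(k_\sigma,k_{\sigma'})+\frac3n\sum_{b,\omega}q(s_{b,\omega}).$$
Since $3q(x)\ge x^2$ on $[0,1]$, averaging (1) over the copies gives
$$Q(S)\ge\epsilon+\alpha/d-(1-s)\quad\text{for every matching }S.\tag{2}$$

We also need a version $Q_O$ that depends on $O$. Write $s_{b,\omega_b}=x_b+y_b$, where $x_b$ comes from $A$ and $y_b\le1$ comes from $T$. Obtain $Q_O$ from $Q$ by replacing each term $q(x_b+y_b)$ with $\hat q(x_b,y_b)$, where
$$\hat q(x,y)=q(x+\bar y)+q'(x+\bar y)(y-\bar y),\qquad \bar y=\min(y,\gamma).$$
For $o\in O$ in slot $\sigma$ of copy $b$, use the counts of $A$ to define
$$\lambda_o(A)=\sum_{\sigma'}w(\sigma,\sigma')\,\lambda(k_\sigma,k_{\sigma'})+3q'(x_b+\gamma).$$
Finally, let $\Lambda_T=\frac1N\sum_{o\in T}\lambda_o(A)$ and $\Lambda=\Lambda_O$.

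**Lemma 2.** *The following hold for a constant $C$ independent of $n$.*

1. *$Q$ and $Q_O$ are monotone and supermodular, with marginals at most $C/N$. They agree when $|T|\le\gamma n$.*
2. *Each $\lambda_o$ is monotone, submodular and at most $C$. The marginals of $\Lambda$ are at most $C/N$, and $\partial_oQ_O(S)\le\lambda_o(A)/N$.*
3. *For $e,e'\notin O$, we have $\partial_{ee'}Q_O(S)\ge0.9\,\partial_{ee'}Q(A)$ and $\partial_{ee'}\Lambda\ge-0.1\,\partial_{ee'}Q(A)$.*
4. *For each fixed $S$, we have $\Lambda\le2\alpha s/d+c(s+2)$ with probability $1-e^{-\Omega(n)}$.*

*Proof.* In each $\kappa$-term, at most one of the two slots meets $O$, and it does so in one element. Items 1–3 for these terms therefore follow from Lemma 1 and the bound on the row sums.

For the remaining terms, note that $0\le q'(x)\le\min(x,20)$ and $q'''=-q''/20$. The function $\hat q$ is continuously differentiable, and its piecewise second partial derivatives are nonnegative. It also satisfies
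$$\hat q_y\le q'(x+\gamma),\qquad \hat q_{xx}=q''(x+\bar y)\Big(1-\frac{y-\bar y}{20}\Big)\ge0.9\,q''(x).$$
This gives items 1–3.

For item 4, bound $\Lambda$ from above by using the counts of $S$ in place of those of $A$. The bound is an average of $n$ independent bounded variables, one per copy. A slot meets $O$ with probability $1/(dZ)$, so the mean is at most
$$\frac{2\alpha}d(1+4\gamma)s+4\gamma Z+\frac{3s}{dZ}+3\gamma\le\frac{2\alpha s}d+c(s+1).$$
Hoeffding's inequality completes the proof. ∎

### 2.3 The Objective and Its Analysis

Let $\eta>0$ be a sufficiently small constant, independent of $n$. Set
$$\tau=\eta c/8,\qquad \beta=\alpha/d+c,\qquad B(s)=\beta s^2+4cs.$$
The function that the algorithm sees is
$$f_0=1-\max(\mu,\tau),\qquad \mu(S)=\exp\big(-s-\eta B(s)+\eta Q(S)\big).$$
The term $B$ refunds the penalty that independent sampling would incur.

To define the true objective, fix three auxiliary functions:

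- $\rho$ is smooth with bounded second derivative, $\rho\ge c/2$, $0\le\rho'\le1$, and $\rho(x)=x$ for $x\ge c$.
- $\varphi$ is smooth, concave and nondecreasing. It is the identity up to $c/16$ and equals a constant $\varphi^*\le c/8$ from $c/8$ on.
- $\psi(u)=e^{-u}$ for $u\le\tau$, and $\psi(u)=e^{-\tau}(1+\tau-u)$ for $u\ge\tau$.

Now put
$$
\begin{aligned}
D&=\big[\Lambda_T-Q_O(S)+Q(A)\big]+t\,\rho\big(B'(a)-\Lambda\big)+\beta\min(t,\tau/3)^2,\\
v&=t\Lambda-\Lambda_T+\varphi(D),\qquad u=t+\eta v,\\
\mu_O(S)&=\mu(A)\,\psi(u),\qquad f_O=1-\max(\mu_O,\tau).
\end{aligned}
$$
This formula equals $\mu$ on typical queries, and it becomes affine in $T$ once $T$ is large. By Lemma 2, $D$ is nondecreasing in $T$ and $D\ge ct/2$.

**Lemma 3.** *For $\eta$ small and $n$ large, $f_O$ is monotone submodular and $f_O(\emptyset)=0$.*

*Proof.* The value at $\emptyset$ is immediate. Put $a_0=2\ln(1/\tau)$. Always $u\ge0$, so $\psi(u)\le1$. If $a\ge a_0$, then $\mu(A)\le e^{-a/2}\le\tau$, and $f_O$ is constant.

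By Fact 1(2), it thus suffices to show that $\mu_O$ is nonincreasing and supermodular for $a\le a_0+1$. On this range, let $C$ denote bounds that are polynomial in $\ln(1/\eta)$ and independent of $n$. Then $C\eta\to0$ as $\eta\to0$. The marginals of $D$ and $v$ are at most $C/N$ in absolute value.

*Case 1: $t\ge1/4$.* Here $\varphi(D)=\varphi^*$ and $u\ge\tau$, so
$$e^{\tau}\mu_O=(\tau-\eta\varphi^*)\,\mu(A)+\frac1N\sum_{o\in O}\mathbf 1[o\notin S]\Big[\mu(A)\big(\tfrac12+\eta\Lambda\big)+\mu(A)\big(\tfrac12-\eta\lambda_o\big)\Big].$$
As functions of $A$, both $-\ln\mu(A)$ and $-\ln\big(\mu(A)(\frac12+\eta\Lambda)\big)$ have marginals at least $1/(2N)$. By Lemma 2(3), their second differences are at most
$$-\eta\,\partial_{ee'}Q+2\eta|\partial_{ee'}\Lambda|+C\eta/N^2\le C\eta/N^2.$$
Fact 1(3) applies to both. Since $\tau\ge\eta\varphi^*$, Fact 1(1) shows that every summand above is nonincreasing and supermodular.

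*Case 2: $t<1/4$.* Write $\mu_O=\exp(-U)$, where
$$U=a+\eta B(a)-\eta Q(A)+\chi(u),\qquad\chi=-\ln\psi.$$
On the relevant range, $1\le\chi'\le3/2$ and $\chi'$ is $3$-Lipschitz. All marginals of $U$ are at least $1/(2N)$, so $\mu_O$ is nonincreasing. We check the three kinds of pairs using Fact 1(4). The factors $\varphi',\rho'\in[0,1]$ below are evaluated at intermediate points.

If $e,e'\notin O$, then
$$
\begin{aligned}
\partial_{ee'}v&\le t(1-\varphi'\rho')\,\partial_{ee'}\Lambda-(1-\varphi')\,\partial_{ee'}\Lambda_T+\varphi'\big(\partial_{ee'}Q(A)-\partial_{ee'}Q_O(S)\big)+C/N^2\\
&\le0.1\,\partial_{ee'}Q(A)+C/N^2.
\end{aligned}
$$
The second line uses $\partial_{ee'}\Lambda\le\partial_{ee'}\Lambda_T\le0$ and Lemma 2(3). Since $|\partial_eu|\le C\eta/N$, we get $\partial_{ee'}U\le C\eta/N^2$. Fact 1(3) applies.

If $e\notin O$ and $o\in O$, then
$$\partial_{eo}v\le-(1-\varphi')\,\partial_e\lambda_o/N-\varphi'\,\partial_{eo}Q_O+C/N^2\le C/N^2.$$
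Again $\partial_{eo}U\le C\eta/N^2$, and Fact 1(3) applies.

Finally let $o,o'\in O$. With $A$ fixed, $u$ is increasing in $T$. Since $\varphi$ is concave and $D$ is nondecreasing in $T$,
$$\partial_{oo'}u\le\eta\max(\partial_{oo'}D,0)\le\frac{2\beta\eta}{N^2}\,\mathbf 1[t<\tau/3].$$
If $t\ge\tau/3$, Fact 1(2) applies to $\psi(u)$. Otherwise $u\le t(1+C\eta)\le\tau$ on all four sets involved. Then $\psi(u)=e^{-u}$, and Fact 1(3) applies. ∎

**Lemma 4.** *For each fixed $S$, we have $f_O(S)=f_0(S)$ with probability $1-e^{-\Omega(n)}$.*

*Proof.* If $s\ge a_0+1$, both values are $1-\tau$. Suppose $s<a_0+1$. Given the states $\omega_b$, the size $|T|$ is a sum of independent indicators with mean at most $s$. So, with probability $1-e^{-\Omega(n)}$, we have $|T|\le\gamma n$ and the bound of Lemma 2(4) holds.

On this event $Q_O(S)=Q(S)$ and $B'(a)-\Lambda\ge c$. Also $t$, $D$ and $u$ are $O(1/n)$. Thus $\rho$ and $\varphi$ act as the identity, $\psi(u)=e^{-u}$, and
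$$u=t+\eta\big(B(s)-B(a)\big)-\eta\big(Q(S)-Q(A)\big).$$
Therefore $\mu_O(S)=\mu(S)$. ∎

*Proof of Theorem 1.* At $S=O$ we have $\mu(A)=1$ and $u\ge1$. Hence $f_O(O)=1-\tau$, which is the optimum. Single elements have value $O(1/N)$.

For a matching $S$, inequality (2) and the bound $B(s)\le\alpha/d+5c$ give
$$\ln\mu(S)\ge-1+(1-\eta)(1-s)+0.95\,\eta\epsilon.$$
Consequently $f_0(S)\le1-1/e-\eta\epsilon/3$.

Fix the random bits of an algorithm and run it on $f_0$. If $c_0$ is small, Lemma 4 and a union bound show that, with probability $1-o(1)$, $f_O$ agrees with $f_0$ on every query and on the output. The algorithm then returns the same matching on $f_O$. Since $\tau=\eta\epsilon/800$, the theorem holds with $\delta=\eta\epsilon/4$. ∎

## 3 The Rounding Obstruction

We now prove Theorem 2. The notation of Section 2 is not used here.

### 3.1 Background

Let $H$ be the union of $d$ independent uniform perfect matchings. Set
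$$k=\lfloor\ln\ln d\rfloor,\qquad L=\lceil\ln^2d\rceil,\qquad h=L^2,\qquad R=d^{10}.$$
We choose $d$ large, then $\epsilon$ small, then $n$ large. The notation $o(1)$ refers to $d\to\infty$. The letter $\zeta$ denotes any error that, for fixed $d$, can be made arbitrarily small by the last two choices.

For every fixed $\theta>0$, standard first-moment bounds give $\sigma>0$ such that, with high probability:

- **(H1)** At most $\sqrt n$ vertices lie on cycles of length at most $1/\theta$.
- **(H2)** Every vertex set $U$ with $|U|\le\sigma n$ spans at most $(1+\theta)|U|$ edges.

We take $\theta$ small in terms of $d$. One more high-probability property is added in Section 3.3. Fix an $H$ with all these properties, and suppose for a contradiction that a random tagged matching satisfies (a)–(c).

The *type* of a matched vertex is the color of its edge in $M$. Let $ns_i$ be the number of edges of $M$ with color $i$. Apply (c) with $P$ uniform on pairs of equal color. Together with (a) and (b), this gives $\mathbb E\sum_i(s_i-1/d)^2\le4\epsilon$. So with probability $1-\zeta$, the matching is *balanced*: $|M|\ge(1-1/d)n$ and every $s_i\le2/d$.

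Since states are rare, each of them lives essentially on a forest. The following lemma is proved in the Appendix.

**Lemma 5.** *For each $M$ one can choose a disjoint union $\mathbb T$ of infinite, properly edge-colored $d$-regular trees, a color-preserving map $\pi:\mathbb T\to H$, and a set $\mathcal M$ of edges of $\mathbb T$ such that:*

1. *$\pi$ maps $\mathcal M$ bijectively onto $M$, and the edges of $\mathcal M$ in any one tree have the same color.*
2. *For all but $\zeta n$ edges $e\in M$ in expectation, every walk of length at most $5R$ from $e$ to an edge of the same state lifts to a walk between the corresponding edges of $\mathcal M$.*

Orient each tree toward one of its ends, and call this direction *up*. The *ray* of an edge $e$ is the upward path $f_0=e,f_1,f_2,\dots$. Let $a_r=a_r(e)$ be the color of $f_r$.

For $r\ge1$, a unique color-preserving automorphism of the tree swaps the endpoints of $f_r$. The *reflection* $\Phi_r(e)$ is the image of $e$ under it. Position $r$ is a *turn* if $a_{r-1}\ne a_{r+1}$. At a turn, the color sequence of $\Phi_r(e)$ is that of $e$ with $a_r$ deleted.

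We say that *most edges* have a property if the expected number of edges of $\mathcal M$ without it is $o(n)$.

### 3.2 Forced Reflections

A *word* is a sequence of colors in which consecutive letters differ. A set of words of a common length is *symmetric* if it is invariant under permutations of the colors. For such a set $\mathcal U$, of length $\ell$, put
$$p_r(\mathcal U)=\frac1n\,\mathbb E\,\#\{e\in\mathcal M:\ a_ra_{r-1}\cdots a_{r-\ell+1}\in\mathcal U\}.$$

**Lemma 6.** *For $1\le r\le2R$,*
$$\mathbb E\,\#\{e\in\mathcal M:\Phi_r(e)\notin\mathcal M\}\le(1/d+\zeta)\,n.\tag{3}$$
*Moreover, if $\mathcal U$ is symmetric of length $\ell\ge2$ and $\ell-1\le r,r'\le2R$, then*
$$|p_r(\mathcal U)-p_{r'}(\mathcal U)|\le2/d.\tag{4}$$

*Proof.* For a word $u=c_1\cdots c_r$, let $\bar u=c_r\cdots c_2c_1c_2\cdots c_r$. Following these colors from a vertex $v$ defines an involution $v\mapsto v\bar u$ that exchanges the two sides of $H$. Put
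$$\Gamma(u;j,j')=\frac1n\,\mathbb E\,\#\{v\text{ on the left}:\ v\text{ has type }j,\ v\bar u\text{ has type }j'\}-\frac1{d^2},$$
and let $\nu(u)=\Gamma(u;c_r,c_r)$. A vertex has type $j$ exactly when its neighbor along color $j$ does. Hence
$$\nu(uj)=\Gamma(u;j,j)\qquad(j\ne c_r).$$
Let $i=c_r$. Counting the pairs in which neither vertex has type $i$ gives
$$\sum_{j,j'\ne i}\Gamma(u;j,j')=\nu(u)+2(1/d-\mathbb Es_i)\pm\zeta.\tag{5}$$

We apply (c) as follows. Let $\mathcal S$ be a set of triples $(u,j,j')$ that is invariant under color permutations and under exchanging $j,j'$. For each triple and each vertex $v$, pair the $j$-edge at $v$ with the $j'$-edge at $v\bar u$. The matrix counting these pairs is symmetric, and all its row sums are $2|\mathcal S|/d$. So (c) bounds the expected number of choices of a triple and a left vertex that have the prescribed types and *different states* by $(|\mathcal S|/d^2+\zeta)n$.

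Sum (5) over a symmetric set $\mathcal U$. The terms with $j\ne j'$ total at most $\zeta$, and the terms $1/d-\mathbb Es_i$ have nonnegative total. Therefore
$$\nu(\mathcal U^+)\ge\nu(\mathcal U)-\zeta,$$
where $\mathcal U^+$ is the set of one-letter extensions and $\nu$ is summed over each set.

Next take triples with $j=j'$, with $uj$ ranging over a symmetric set $\mathcal U'$ of length $r+1$. The same bound shows that, in expectation, at least $(\nu(\mathcal U')-\zeta)n$ pairs $(v,v\bar u)$ have type $j$ and the *same state*.

Apart from $\zeta n$ exceptions, each such pair lifts to two edges of $\mathcal M$ that are mirror images in the central edge of the path. Let $e$ be the one below that edge. Then $a_r\cdots a_0=uj$ and $\Phi_r(e)\in\mathcal M$, and $e$ determines the pair.

Taking $\mathcal U'$ to consist of all extensions of $\mathcal U$ to length $r+1$, we conclude that
$$\mathbb E\,\#\{e\in\mathcal M:\ a_r\cdots a_{r-\ell+1}\in\mathcal U,\ \Phi_r(e)\in\mathcal M\}\ge(\nu(\mathcal U)-\zeta)\,n.$$
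The one-letter words have total $\nu$ equal to $\mathbb E|M|/n-1/d$, which proves (3). It also follows that the words of length $\ell$ have total $\nu$ at least $1-1/d-\zeta$. Applying the last display to $\mathcal U$ and to its complement gives
$$\nu(\mathcal U)-\zeta\le p_r(\mathcal U)\le\nu(\mathcal U)+1/d+\zeta,$$
which proves (4). ∎

The rest of the proof shows that (3) cannot hold for all $r$.

### 3.3 Forests with Short Descriptions

A *template* consists of a finite, properly edge-colored rooted forest $F$, a matching $A$ in $F$, and an image in $V(H)$ for each root. The graph $H$ extends the root images to a color-preserving map $\pi$. Write $|F|$ for the number of vertices, and set
$$t=|F|/n,\qquad \xi=1-|\pi(F)|/|F|.$$
Two edges of $A$ *collide* if their images share a vertex.

A color is *heavy* if it appears on more than $|F|/k$ edges of $F$, and *light* otherwise. There are fewer than $k$ heavy colors. We use two sets of endpoints of the light edges of $A$:

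- $X_1$ contains their lower endpoints. Put $b_1=1$.
- $X_2$ contains each endpoint that has a light edge among the first $k$ edges above it in $F$. Put $b_2=k^k$.

**Lemma 7.** *Fix a template with $t\ge d^{-3}$, and let $(X,b)$ be $(X_1,b_1)$ or $(X_2,b_2)$. Outside an event of probability $\exp(-t^3n/(2k^2b^2))$ over $H$, either (H1) fails or $A$ contains at least*
$$\frac{|X|^2}{4n}-O\Big(b\xi+t+\frac1k\Big)\frac{|F|^2}n$$
*disjoint colliding pairs. The implied constant is absolute.*

*Proof.* Reveal all heavy matchings. Deleting the light edges splits $F$ into *clumps*. Each clump contains at most $b$ vertices of $X$, all within distance $k$ of its top. Root clumps contain none.

Process the other clumps with parents first. Each clump is placed by revealing the light edge above it. Call the step *stale* if that edge of $H$ was already revealed, and *fresh* otherwise. A stale step repeats a vertex image, so there are at most $\xi|F|$ stale steps.

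Initially all edges of $A$ are *active*. In a fresh step, a *hit* is a vertex of $X$ in the clump, on an active edge, whose image equals that of an earlier vertex of $X$ on an active edge. Each hit gives a colliding pair. Record a maximal disjoint set of these pairs and deactivate their edges.

Two pairs from one step can overlap only if two images in the clump coincide or are joined by a light edge. In either case the clump lands within distance $3k$ of a cycle of length at most $2k+1$. Fresh steps land on any given vertex at most $d$ times. So under (H1), all but $\zeta n$ hits are recorded.

We may assume that fewer than $|F|^2/n$ pairs are recorded. Then at most $(4t+b\xi)|F|$ vertices of $X$ lie on inactive edges or in stale clumps. Consider any other vertex of $X$, and suppose it is the $i$-th one placed on its side of $H$. It has at least $i-b-(4t+\xi)|F|$ distinct targets for a hit.

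The top of its clump lands uniformly among the vertices whose edge of the relevant light color is unrevealed. This excludes at most $|F|/k$ vertices. The vertex itself is the image of the top under a known bijection. Its conditional probability of a hit is therefore at least
$$\frac{i-b-(4t+\xi+1/k)|F|}{n}.$$
The indices $i$, over both sides, sum to at least $|X|^2/4$. So the conditional expectations of the numbers of hits sum to the claimed bound. There are at most $|F|$ steps, each with at most $b$ hits. Azuma's inequality, with deviation $|F|^2/(kn)$, finishes the proof. ∎

Call a template *short* if it has a description of at most $t^3n/(10k^2b^2)$ bits that does not refer to $H$. We use only the encodings specified below. By a union bound, we may assume that the conclusion of Lemma 7 holds for all short templates with $t\ge d^{-3}$.

If $F\subseteq\mathbb T$, then two edges of $\mathcal M$ never collide. For these templates we obtain
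$$|A\setminus\mathcal M|\ge\frac{|X|^2}{4n}-O\Big(b\xi+t+\frac1k\Big)\frac{|F|^2}n.\tag{6}$$

Our forests will be unions of connected subtrees of $\mathbb T$, called *patterns*. We describe each pattern as an abstract rooted colored tree. We then give a spanning forest of their intersection graph, one shared vertex for each of its edges, and the multiset of root images. Components are listed in the order of their root images. Because the coloring is proper, these data determine the union. For $q$ patterns with at most $m$ vertices each, the data beyond the patterns themselves take
$$O\big(q\ln m+q\ln(2+n/q)\big)\ \text{bits}.\tag{7}$$

**Lemma 8.** *Uniformly for $L\le r\le2R$, most edges have more than two colors among $a_{r-L},\dots,a_r$.*

*Proof.* A *run* is a two-colored path in $\mathbb T$ with $2L-1$ edges whose odd-numbered edges are in $\mathcal M$. A *link* is an edge joining two edges of $\mathcal M$. Since $\mathbb T$ is a forest, there are at most $n$ links.

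Each link lies on one maximal two-colored $\mathcal M$-alternating path. If such a path has $m\ge L$ edges of $\mathcal M$, then it has $m-1$ links, and those $m$ edges can be covered by at most $3(m-1)/L$ runs. Hence $3n/L$ runs cover all edges of $\mathcal M$ that lie on runs.

Suppose $M$ is balanced and there are at least $n/k$ such edges. Take a subfamily covering between $n/k$ and $n/k+L$ of them. Let $F$ be its union and $A$ the covered edges. By (7), this template has a description of $O(n/\ln d)$ bits, so it is short for $b=1$.

Here $\xi=0$, $t=O(1/k)$ and $|F|=2|A|$. Balance gives $|X_1|\ge|A|-2kn/d$. The right side of (6) is then positive, which contradicts $A\subseteq\mathcal M$.

Thus most edges lie on no run. If $a_0,\dots,a_L$ use two colors and $\Phi_1(e),\dots,\Phi_{L-1}(e)\in\mathcal M$, then $e$ lies on a run. So (3) proves the case $r=L$, and (4) gives the other cases. ∎

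### 3.4 Blocks and Edits

Give each tree an integer depth function that increases downward, and choose a uniform residue modulo $h$. The *root* of $e\in\mathcal M$ is the first vertex with that depth residue at or above the upper endpoint of $e$. Let $\operatorname{dep}(e)<h$ be the distance between these two vertices.

Edges with the same root form a *block*. Its *hull* consists of these edges and their paths to the root. A block is *large* if it has at least $d^{30}$ edges.

**Lemma 9.** *Most edges lie in large blocks.*

*Proof.* In a block $B$, count the pairs $(e,r)$ such that $r\le\operatorname{dep}(e)$ is a turn and $\Phi_r(e)\in\mathcal M$. For these pairs, $\Phi_r(e)\in B$.

Let $n_x$ count the edges of $B$ whose upper endpoint is at or below $x$, and let $x'$ be the parent of $x$. At turns, reflection in $xx'$ injects edges counted by $n_x$ into edges counted by $n_{x'}-n_x$. So $xx'$ accounts for at most
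$$\min(n_x,\,n_{x'}-n_x)\le n_x\log_2(n_{x'}/n_x)$$
pairs. These bounds telescope along each ray, for a total of at most $|B|\log_2|B|$. Blocks that are not large therefore contain $O(n\ln d)$ pairs altogether.

On the other hand, most edges have $\operatorname{dep}(e)\ge h/k$. By (3), most edges have all of their first $h$ reflections in $\mathcal M$. Now apply Lemma 8 and Markov's inequality to the first $\lfloor L/k\rfloor$ consecutive windows of length $L$. This shows that most edges have at least $L/(3k)$ turns before position $h/k$. Since $L/k\gg\ln d$, the lemma follows. ∎

Call a hull vertex *extra* if it is not an endpoint of an edge of its block. An extra vertex is either the root or lies at most $h$ steps above an edge $e\in\mathcal M$ with $\Phi_1(e)\notin\mathcal M$.

Call an outcome *good* if $M$ is balanced and the large blocks have at most $d^{-0.9}n$ extra vertices in total. By (3), an outcome is good with probability $1-O(hd^{-0.1})$.

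**Edits.** Consider a large block. Let $z_j$ be the $j$-th ancestor of its root, and let $\beta_j$ be the color of the $j$-th edge above its root. For $h\le j\le R$, we define two kinds of *edits*:

- A *deletion* at $j$ is allowed if $\beta_{j-1}\ne\beta_{j+1}$. It hangs a copy of the hull at the vertex reached from $z_j$ by following $\beta_{j-1}\cdots\beta_1$.
- A *substitution* at $j$ uses a color $c\notin\{\beta_{j-1},\beta_j,\beta_{j+1}\}$. It hangs a copy at the vertex reached from $z_j$ by following $c\beta_{j-1}\cdots\beta_1$.

Different edits of the same kind on one block give disjoint copies. For an edge $e$ of the block, the edit acts at position $r=j+\operatorname{dep}(e)$ of its ray. A deletion maps $e$ to $\Phi_r(e)$.

An *edit family* chooses edits for each large block. Either all are deletions, and we put $D=R$, or all are substitutions, and we put $D=dR$. Each block thus has at most $D$ edits. Let $y(g)$ count the pairs (edge of a block, chosen edit) with image $g$, and put
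$$W=\sum_gy(g)\le Dn,\qquad W_{\rm out}=\sum_{g\notin\mathcal M}y(g).$$
The image $g$, the position $r$ and the original color $a_r$ determine the pair. Hence $y\le d(R+h)$. For deletions, (3) gives
$$\mathbb E\,W_{\rm out}\le(1+o(1))\,Rn/d.\tag{8}$$

**Sampling.** Fix a good outcome, an edit family and a number $Y$ such that
$$W\ge d^{-0.1}Dn,\qquad y\le Y,\qquad D\le Y\le2dR.\tag{9}$$
For a constant $\lambda>0$, sample each large block independently with probability $p=\lambda/Y$. The pattern of a sampled block consists of the path from its root to $z_R$, its edited copies, and the paths attaching them. Let $F$ be the union of these patterns.

Let $\hat y(g)$ be the contribution of the sampled blocks to $y(g)$. It is binomial with parameters $y(g)$ and $p$. Put $A_i=\{g:\hat y(g)\ge i\}$ for $i\ge1$. Each $A_i$ is a matching, since its edges in any one tree have the same color.

Every count used below changes by an amount bounded in terms of $d$ when one block is resampled. We may therefore fix a sample in which all these counts are within $\zeta n$ of their means. We suppress these errors. The sample has the following properties.

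1. $\sum\hat y=pW$ and $\sum_{g\notin\mathcal M}\hat y(g)=pW_{\rm out}$. Also $|A_1|\ge\sum_g(1-e^{-py(g)})\ge pW/(1+\lambda)$.
2. At most $pD\big(d^{-0.9}+O(R/d^{30})\big)n\le2d^{-0.8}pW$ vertices of $F$ are not endpoints of $A_1$. Since $\pi$ is injective on the endpoints of $\mathcal M$, it follows that
$$|F|\le3pW,\qquad \xi|F|\le2pW_{\rm out}+2d^{-0.8}pW.$$
3. By balance, at most $2kpDn/d=o(pW)$ edges of $A_1$ are heavy.
4. Each template $(F,A_i)$ is short for both values of $b$.

To verify the last property, note that a hull costs $O(\ln d)$ bits per vertex. The ray colors and the list of edits cost $O(dR)$ bits, which is less than the size of a large block. Together with (7), the total is $O(n\ln d/R)$ bits. On the other hand, $t=\Omega(d^{-1.1})$ and $k^k=d^{o(1)}$.

**Lemma 10.** *There is an absolute constant $c_1\in(0,1)$ such that, for a good outcome satisfying (9),*
$$W_{\rm out}\ge c_1W^2/(Yn).$$

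*Proof.* Let $\lambda$ be a small absolute constant, and put $c_1=\lambda/20$. Since $W\le Yn$, we may assume $W_{\rm out}\le\lambda W$. Then $t\le3\lambda$, $\xi\le2\lambda+o(1)$ and $|X_1|\ge(\frac12-o(1))pW$. For small $\lambda$, inequality (6) gives
$$pW_{\rm out}\ge|A_1\setminus\mathcal M|\ge\frac{(pW)^2}{20n}.$$
Dividing by $p$ proves the claim. ∎

**Lemma 11.** *Uniformly for $k\le r\le2R$, most edges have pairwise distinct colors $a_{r-k},\dots,a_r$.*

*Proof.* Call position $r$ a *repeat* if $a_r\in\{a_{r-k},\dots,a_{r-1}\}$. Consider the family of all deletions at repeats. Given the image and the position, there are at most $k$ choices for the deleted color. So we may take $Y=k(R+h)$.

If the outcome is good and $W\ge d^{-0.1}Rn$, then Lemma 10 gives $W_{\rm out}\ge d^{-0.3}Rn$. By (8), this event has probability $O(d^{-0.7})$. Therefore
$$\mathbb EW=O(hd^{-0.1}Rn).$$

Let $3h\le r\le R/2$, and suppose that $a_{r-k},\dots,a_r$ are not distinct. Then some position in $(r-k,r]$ is a repeat. If a position is not a turn, the next position is a repeat. Consequently, either some position in $(r-k,r+L]$ is both a repeat and a turn, or $a_r,\dots,a_{r+L}$ use only two colors.

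Average over $r$. Among edges in large blocks, the first alternative has expected frequency $O(Lhd^{-0.1})=o(1)$. Lemma 8 handles the second alternative, and Lemma 9 handles the other blocks. So the claim holds for some $r$, and (4) extends it to all $r$. ∎

### 3.5 Proof of Theorem 2

Consider the family of all deletions. By Lemmas 9 and 11 and Markov's inequality, the following hold with probability $1-o(1)$:

- The outcome is good.
- All but $o(n)$ edges lie in large blocks and have distinct colors $a_1,\dots,a_k$.
- $W=(1-o(1))Rn$.

Fix such an outcome. We show that $W_{\rm out}\ge(1+c_2^2)Rn/d$, where $c_2=c_1/2$. For large $d$, this contradicts (8).

Put $Y=d(R+h)$ and $x(g)=y(g)/Y\in[0,1]$. Then $\sum_gx(g)=(1-o(1))n/d$.

**Step 1: the weights are spread out.** Write $y(g)=\sum_ry_r(g)$ according to the deleted position $r$. Two distinct edges counted by $y_r(g)$ are images of each other under substitutions.

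The family of all substitutions has total weight $(1-o(1))dRn$. By Lemma 10, at most $(1-c_1+o(1))dRn$ of this weight lies in $\mathcal M$. Hence
$$\sum_{g,r}y_r(g)\big(y_r(g)-1\big)\le(1-c_1+o(1))\,dRn.$$
There are at most $R+h$ positions, so the Cauchy–Schwarz inequality gives
$$\sum_gx(g)^2\le(1-c_2)\,n/d.\tag{10}$$

**Step 2: every level set has collisions.** We may assume $W_{\rm out}\le2Rn/d$. Sample the deletion family with $\lambda=K$, a large constant integer. Then $|F|=\Theta(n/d)$ and $\xi=O(d^{-0.8})$, so $k^k\xi=o(1)$.

A deletion preserves $a_1,\dots,a_k$, and among any $k$ distinct colors one is light. So all but $o(n/d)$ edges of each $A_i$ have both endpoints in $X_2$. Apply (6) with $X=X_2$ to $A_1,\dots,A_K$. With $\alpha_i=d|A_i|/n$, we get
$$pW_{\rm out}\ge\sum_{i=1}^K|A_i\setminus\mathcal M|\ge\Big(\sum_{i=1}^K\alpha_i^2-o(1)\Big)\frac n{d^2}.\tag{11}$$

**Step 3: combining the bounds.** Put $\hat x=\min(\hat y,K)/K$. The variable $\hat y$ has mean $Kx$ and variance at most $Kx$. Thus $\mathbb E\hat x^2\le x^2+x/K$, where the expectation is over the sample.

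We also have $\mathbb E(\hat y-K)_+\le2x\sqrt K$. For $x\ge1/2$ this follows from the standard deviation. For $x<1/2$ it follows from $(\hat y-K)_+\le2(\hat y-Kx)^2/K$. Hence $\mathbb E\hat x\ge x(1-2/\sqrt K)$. Using (10), we obtain
$$
\begin{aligned}
\frac1K\sum_i\alpha_i&=\frac dn\sum_g\hat x(g)\ge1-O(K^{-1/2}),\\
\frac1K\sum_i\frac{2i-1}K\,\alpha_i&=\frac dn\sum_g\hat x(g)^2\le1-c_2+O(1/K).
\end{aligned}
$$
Let $\theta_i=1+c_2\big(1-\frac{2i-1}K\big)$. The average of $\theta_i^2$ is at most $1+c_2^2/3$. By the last two bounds, the average of $\theta_i\alpha_i$ is at least $1+c_2^2-O(K^{-1/2})$. Since $\alpha_i^2\ge2\theta_i\alpha_i-\theta_i^2$, a sufficiently large $K$ gives
$$\frac1K\sum_i\alpha_i^2\ge1+\tfrac32c_2^2.$$
Substituting this and $p=K/(d(R+h))$ into (11) yields $W_{\rm out}\ge(1+c_2^2)Rn/d$. This is the required contradiction. ∎

## 4 Extensions

### 4.1 Robust maximization

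For a fixed number of objectives and one matroid, a single feasible set achieves a $1-1/e-\epsilon$ fraction of the robust optimum (Chekuri et al., 2010). Repeating the objective in Theorem 1 and adding free matroids shows that this guarantee does not extend.

**Corollary 1.** *For any $k\ge1$ objectives and any $r\ge2$ matroids, no algorithm with polynomially many value queries approximates $\max_{S\in\bigcap_j\mathcal I_j}\min_{i\le k}f_i(S)$ within $1-1/e-\delta/2$ by a feasible set. In particular, every polynomial-time subroutine for two matroids in the scheme of Torrico et al. (2017) has $\beta>1/e+\delta/2$.*

### 4.2 Nearly perfect matchings

Chekuri et al. (2026) find a common independent set of nearly maximum size whose value is at least $1/2-\epsilon$ times that of the best common base. Our hidden optimum is a common base, so Theorem 1 applies to their benchmark.

**Corollary 2.** *With polynomially many value queries, this factor cannot be raised to $1-1/e-\delta/2$, however much the size requirement is relaxed.*

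### 4.3 Limitations

Theorem 1 separates two matroids from one, but it does not locate the optimal ratio. We have not computed $\delta$. The construction uses parallel edges and a general submodular objective, so it does not settle the cases of simple bipartite graphs or coverage functions.

## A Remaining Proofs

*Proof of Lemma 1.* Choose a smooth nonincreasing function $\theta$ that equals $1$ on $[0,2]$, vanishes beyond some $x_0$, and satisfies
$$x|\theta'(x)|+x^2|\theta''(x)|\le\gamma/200.$$
A fixed cutoff function applied to a small multiple of $\ln(x/2)$ has these properties. With $x=k+k'$ and $J$ large, set
$$\kappa(k,k')=kk'\,\theta(x)+\gamma q_J(x),\qquad \lambda(k,k')=\gamma\,q_J'\big(k'/\gamma+2(x+1)\big).$$
Item 1 is immediate, and the upper bound on $\lambda$ follows from $q_J'(z)\le z$.

The pure second partial derivatives of $\kappa$ equal $\gamma e^{-x/J}$, and the mixed one equals $\theta(x)+\gamma e^{-x/J}$, up to errors of at most $\gamma/100$. These errors vanish for $x\ge x_0$. For large $J$, all three derivatives are therefore positive, and a unit shift multiplies each by at least $0.9$.

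The second partial derivatives of $\lambda$ are negative, with absolute value at most $9e^{-x/J}/(\gamma J)$. Integrating these estimates proves item 3.

The gradient of $\kappa$ vanishes at the origin, so its first differences are nonnegative. They satisfy
$$\kappa(k+1,k')-\kappa(k,k')\le k'\theta(x)+\gamma q_J'(x+1).$$
For $x\ge x_0$, this is at most $\lambda(k,k')$. At the finitely many other integer points it is at most $k'+\gamma(x+1)$, while $\lambda(k,k')\to k'+2\gamma(x+1)$ as $J\to\infty$. This proves item 2. ∎

*Proof of Lemma 5.* By (b), the states with $s_\omega>\sqrt\epsilon$ contain at most $\sqrt\epsilon\,n$ edges in expectation. Give each of those edges its own tree.

For any other state $\omega$, let $U_\omega$ be the set of vertices within distance $5R$ of its edges. Put $m=2d^{5R+1}$. Then $|U_\omega|\le ms_\omega n\le\sigma n$ for small $\epsilon$, and every vertex lies in at most $m$ of these sets.

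Choose a spanning forest of $H[U_\omega]$ that contains the edges of state $\omega$. Apply (H2) to the union of the components that contain a cycle. Each such component either has at least $1/\theta$ vertices or contains a cycle counted in (H1). So the forest omits at most $2\theta|U_\omega|$ edges, plus one for each vertex of $U_\omega$ counted in (H1).

Over all states, at most $2\theta mn+m\sqrt n$ edges are omitted. Each omitted edge is within distance $5R$ of at most $m$ edges of $M$. Choosing $\theta$ small, and then $\epsilon$ small and $n$ large, leaves only $\zeta n$ affected edges.

Embed each tree of each spanning forest in its own infinite colored tree, and extend its map to $H$ by following colors. Let $\mathcal M$ consist of the resulting lifts of the edges of $M$, each taken in the forest of its own state. Every walk of length at most $5R$ from an unaffected edge stays in its spanning forest, so it lifts as required. ∎
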